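# Single-colour interfaces of the Ashkin–Teller model at the parafermionic point have fractal dimension 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fractal dimension of the interfaces separating one colour from the other three in the $Z_4$ spin representation of the Ashkin–Teller (AT) model. At the Fateev–Zamolodchikov (FZ) point, simulations and parafermionic field theory have assigned them the values $17/12$ and $23/16$, depending on the boundary conditions. We prove that their mean length in an $L\times L$ square is $L^{3/2+o(1)}$ in all these cases. We also prove that the single-colour cluster attached to a fixed boundary converges to the CLE$_4$ carpet. Both results hold on an interval of the critical line containing the FZ point.

## 1. Introduction and motivation

The critical interfaces of the $O(n)$ and Potts models are described by Schramm–Loewner evolutions (SLE) and conformal loop ensembles (CLE), and their dimensions are known exactly. Much less is known when the critical theory has an extended symmetry. The simplest test case is the $Z_4$ spin model at its FZ point. It is described by $Z_4$ parafermions and lies on the critical line of the AT model.

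Santachiara [1] predicted the dimension $17/12$ for the interface created by the boundary condition $(1|2+3+4)$, and simulations supported this value [2]. Picco and Santachiara [3] then measured a large family of interfaces and found three values:

- $d_1\simeq17/12$, notably for $(1|2+3+4)$;
- $d_2\simeq3/2$, notably for $(1+3|2+4)$;
- $d_3\simeq23/16$ for $(1|2)$ and $(1|3)$, and for the boundary of the colour-1 cluster in $(1|2+3)$ and $(1|2+4)$.

They proposed to relate these values to the modules of the parafermionic algebra. The rest of the critical line was studied in [4,5], Ikhlef and Rajabpour [6] gave a theoretical argument for $d_2$, and refined measurements [7] were again found consistent with [1].

Rigorous scaling limits have recently become available. The six-vertex height function converges to the Gaussian free field (GFF) in the plane [8] and in domains [9]. The AT current clusters converge to two-valued sets of the GFF [10], as conjectured in [11] (see also [12]). The polarisation field at the FZ point [13] and the four-state Potts random-cluster model [14] have also been treated. These works concern heights, fields and *bond* clusters. A *spin* cluster is a union of bond clusters, and in the Ising and three-state Potts models it is a different fractal. The two are expected to coincide in the four-state Potts model (see [4,15]). We show that they coincide at the FZ point, and we compute the exponent measured in [3].

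Both theorems hold in the range of couplings given in Section 2, which contains the FZ point.

**Theorem 1.** *For every nonempty $B\subset\{2,3,4\}$, the interface bounding the colour-1 cluster in an $L\times L$ square with boundary condition $(1|B)$ has mean length*
$$\langle l\rangle=L^{3/2+o(1)}.$$

**Theorem 2.** *Fix colour 1 on the boundary of a Jordan domain $D$, and let the mesh tend to zero.*

*(a) The colour-1 cluster of the boundary converges in law, in the Hausdorff metric, to the CLE$_4$ carpet.*

*(b) Almost surely, every limit of colour-1 interface arcs that lies inside $D$ and is not a point has Hausdorff dimension $3/2$.*

Thus $d_1=d_3=3/2$ for these interfaces, and neither $17/12$ nor $23/16$ is their asymptotic dimension. The mechanism is that a path of equal spins acts as a fixed boundary. We show that long dual paths never reach such a boundary, however rough it is, so the path must be accompanied by a bond cluster. The proofs use the preprints [9] and [10] as inputs; these are stated in Section 3.1.

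## 2. The model

Each site of the square lattice carries a colour $S_i=1,2,3,4$, corresponding to $(\sigma_i,\tau_i)=(+,+),(+,-),(-,-),(-,+)$. The Hamiltonian is
$$H=-\sum_{\langle ij\rangle}\big[K(\sigma_i\sigma_j+\tau_i\tau_j)+K_4\,\sigma_i\sigma_j\tau_i\tau_j\big].$$
On the critical line $\sinh2K=e^{-2K_4}$, $K_4\le K$, put $w=\coth 2K\in(1,2]$. Up to a common factor, an edge has weight $w+1$, $1$ or $w-1$ according as $S_i-S_j=0$, $\pm1$ or $2$ modulo 4. The decoupled Ising point is $w=\sqrt2$, and the FZ point is $w=\sqrt{2+\sqrt2}$.

We assume that $\sqrt3\le w<2$, or that $w$ is sufficiently close to $\sqrt2$. This restriction is needed only for input (B) below.

Write $t_i=\sigma_i\tau_i$ and $x_i=\mathbf 1[S_i=1]$. A *1-path* is a nearest-neighbour path of colour 1. *Interfaces* consist of the dual edges separating colour 1 from the other colours. Where four such edges meet, they are paired so that the diagonal sites of colour 1 stay disconnected. Each interface arc therefore runs alongside a 1-path.

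In the condition $(1|B)$, the left half of the boundary has colour 1 and the spins of the right half are summed over $B$. An interface $\gamma$, with $l$ edges, then joins the midpoints of the bottom and top sides. By the symmetry $2\leftrightarrow4$ we may assume that $4\in B$ implies $2\in B$.

We use the bond representation of [16]. A set $\omega$ of open edges is sampled together with the spins, with weight
$$\prod_{ij\in\omega}2\,\mathbf 1[S_i=S_j]\ \prod_{ij\notin\omega}(w-1)^{\mathbf 1[t_i=t_j]}.\tag{1}$$
Summing over $\omega$ restores the spin weights. Given $(t,\omega)$, the clusters containing no constrained site carry independent fair signs $\sigma$.

Let $\omega^\pm$ be the open edges on which $t=\pm$. An $\omega^*$-path is a dual path crossing only closed edges. An $(\omega^+)^*$-path is a dual path crossing no edge of $\omega^+$. Interfaces are $\omega^*$-paths.

A *wired domain* $\Omega$ is the interior of a simple circuit of one colour $s$, whose edges count as open. Its law is $P^s_\Omega$, and its *sign* is the value of $t$ on the circuit. Call a hole of an $\omega^*$-cluster $\mathcal H$ *odd* if the values of $t$ on its rim and on the outer rim of $\mathcal H$ differ. With independent fair signs $\epsilon_{\mathcal H}$,
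$$h_\delta(v)=2\sum_{\mathcal H}\epsilon_{\mathcal H}\,\mathbf 1[v\text{ lies in an odd hole of }\mathcal H]\tag{2}$$
is the six-vertex height function with weights $(1,1,w)$ [10,16]. The sign $t$ flips each time the height changes by 2.

Below, $\delta$ is the mesh, $B_r$ is a disc of radius $r$, and we omit lattice rounding. Constants $c,C$ depend only on $w$ and on the shapes involved.

## 3. Boundary conditions and their bond representation

### 3.1 Known results

**(A) Circuit estimate** [8,17]. In a wired disc of either sign, consider a concentric annulus of ratio 2 whose radii are a small fixed fraction of that of the disc. It contains an $\omega^+$ circuit with probability at least $c$, at every scale. The same holds for $\omega^-$.

**(B) Heights in rough domains** [9]. If wired domains $\Omega_\delta$ converge to $\Omega$ in the Carathéodory sense, then $h_\delta$ converges to a fixed multiple of the zero-boundary GFF in $\Omega$. This holds against test functions and for pointwise correlations. If there is instead one wired arc at height 0 and one free arc at height 1, the mean height converges to the harmonic measure of the free arc.

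**(C) Dual clusters** [10]. Let wired lattice polygons converge uniformly, as curves, to the boundary of a Jordan domain $D$. Put $\lambda=\pi/2$ and $a=\sqrt{2\pi\arcsin(w/2)}$, so that $\lambda<a\le2\lambda$. Then $ah_\delta$ converges to the GFF $h$ with covariance $-\log|z-z'|+O(1)$.

Jointly, the $\omega^*$-clusters converge to the following *limit clusters*. Draw the CLE$_4$ loops of $h$, which have inner values $\pm2\lambda$. Inside each loop, keep the two-valued set whose holes have labels $0$ and $\pm2a$, together with the loop itself. Repeat in each hole, relative to its label.

Only finitely many limit clusters exceed any given diameter. Each macroscopic lattice cluster is Hausdorff-close to one of them, and conversely.

**(D) Two-valued sets** [18,19,20]. The set $\mathbb A_{-b,b'}$ is the unique thin local set of the GFF with boundary values $-b,b'$, in the sense of [18]. Its holes are Jordan domains, and finitely many exceed any given diameter. In each hole the field is the label plus a zero-boundary GFF. If $b,b'\ge2\lambda$, the holes touch neither each other nor the boundary. Their boundaries are traced by SLE$_4$-type level lines, so each subarc has dimension $3/2$ [21].

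Finally, for CLE$_4$ in a disc, the probability that some loop meets the concentric disc $B_r$ and leaves a fixed concentric disc is at most $Cr^{1/2}$ [22, Section 3].

We count $D$ as a hole with label 0. The *carpet* $X_O$ of a hole $O$ is $\overline O$ minus the interiors of the CLE$_4$ loops drawn in $O$. If $O$ has label $2ak$, we call $O$ and $X_O$ *positive* when $(-1)^k$ equals the sign of $\partial D$. Two properties follow.

**(P1)** *Positive carpets are pairwise disjoint, and finitely many exceed any given diameter.*

Indeed, take a loop of value $+2\lambda$ drawn in a positive hole, and continue the construction inside it until the next positive holes appear. By uniqueness this produces $\mathbb A_{-2\lambda,\,4a-2\lambda}$. If $D$ is not positive, the first positive holes are those of $\mathbb A_{-2a,2a}$. In both cases the two levels have absolute value at least $2\lambda$, so (D) applies.

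**(P2)** *For a limit cluster $\mathcal A$, each carpet $X_O$ lies in the closure of one component of $D\setminus\mathcal A$. Moreover $X_O\cap\mathcal A$ lies in one Jordan curve.*

This curve is the outer loop of $\mathcal A$ if $\mathcal A\subset O$, and $\partial O$ otherwise.

### 3.2 Comparing boundary conditions

Restrict each spin to a set $A_v$ of colours. Call the restriction *admissible* if $4\in A_v$ implies $2\in A_v$. If also $3\in A_v$ implies $1\in A_v$, call the law of $(t,\omega)$ *regular*. In regular laws we also allow sites with the same prescribed $t$ to be identified.

Revealing edges, together with $t$ at their ends, preserves regularity. We order configurations increasingly in $t$ and $\omega^+$, and decreasingly in $\omega^-$. The following lemma is a variant of the one in [17].

**Lemma 1.** *Regular laws satisfy the FKG inequality.*

*Proof.* Put $U=\{t=+\}$. Up to one-site factors, $t$ has weight $Z_+(U)Z_-(U^c)$, where
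$$Z_\pm(U)=\sum_\sigma\prod_{ij\subset U}(w+\sigma_i\sigma_j)$$
and all constrained signs $\sigma$ equal $+$. Adding an edge multiplies this sum by $w+\langle\sigma_i\sigma_j\rangle\ge1$. By Griffiths' inequality, this factor increases with the set of edges already present. Hence $t$ satisfies the FKG lattice condition.

Given $t$, the sets $\omega^+$ and $\omega^-$ are independent FK–Ising configurations. They are stochastically increasing in $U$ and $U^c$ respectively, and the claim follows. ∎

We record three consequences.

**Crossing bounds.** By (A) and FKG, small circuits can be glued together. So under any regular law, a tube or annulus whose neighbourhood is unconstrained contains an $\omega^\pm$ crossing or circuit with probability at least $c$. For $\omega^+$ this remains true if the region is cut by a wired boundary of sign $+$, with the edges beyond it counted as open. Indeed, that amounts to conditioning on an increasing event.

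**Frustration.** For an admissible restriction, the law of $(t,\omega)$ is $\nu(\,\cdot\mid\mathcal D)$. Here $\nu$ is the regular law obtained by replacing 3 with 1 wherever 3 is allowed and 1 is not. The event $\mathcal D$ says that no $\omega^+$-path joins such a site to a site where 1 is allowed and 3 is not. Since $\mathcal D$ is decreasing, the crossing bounds for $\omega^-$ still hold. Conditioning on values of $x$ preserves admissibility.

**Markov property.** Suppose a set of faces has been revealed, and all edges between revealed and unrevealed faces belong to $\omega^+$. By (1), the rest has the same law as if every edge of the revealed faces belonged to $\omega^+$.

The next lemma adapts the usual mixing argument for random-cluster models [23].

**Lemma 2.** *(i) Let $W\Subset W'$ be topological discs and $\nu$ a regular law. Suppose a neighbourhood of $W'$ is unconstrained, except possibly for a wired boundary of sign $+$. Let $F$ be the event that $\partial W'$ is $\omega^+$-open. Then $\nu(E)\le C\nu(E\mid F)$ for all $E$ determined by $(t,\omega)$ in $W$. The same holds with signs reversed.*

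*(ii) For an admissible restriction leaving $B_{8n}$ unconstrained, and all $E$ determined by $x$ in $B_n$,*
$$P(E)\le C\,P^2_{B_{4n}}(E).$$

*Proof.* (i) Reveal $W$ and the $(\omega^+)^*$-clusters meeting it. Given the configuration in $W$, an $\omega^+$ circuit surrounds $W$ inside $W'$ with probability at least $c$. The revealed set then stays inside $W'$. By the Markov property and FKG, $F$ then has conditional probability at least $\nu(F)$. Thus $\nu(E\cap F)\ge c\,\nu(E)\nu(F)$.

(ii) Given $x$ in $B_n$, there is an $\omega^-$ circuit in $B_{7n}\setminus B_{5n}$ with probability at least $c$. Condition on the outermost one, with interior $\Omega$. Colours 2 and 4 on $\partial\Omega$ give the same law to $x$, so $P(E)\le C\sup_\Omega P^2_\Omega(E)$.

Now repeat the proof of (i) under $P^2_\Omega$, with signs reversed, $W=B_n$ and $W'=B_{4n}$. The circuit bound holds given $x$ in $B_n$. The circuit encloses all $\omega^+$-clusters meeting $B_n$, so their colours do not affect the outside. ∎

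**Lemma 3.** *Fix $\varepsilon>0$, and consider wired domains inside a fixed disc. The following numbers are tight:*

*(i) for sign $+$, the number of $(\omega^+)^*$-clusters of diameter at least $\varepsilon$;*

*(ii) for either sign, the number of $\omega^+$-clusters of diameter at least $\varepsilon$ meeting a fixed interior compact set.*

*Proof.* (i) The crossing bounds give probability at least $c(\varepsilon)$ that there is no such cluster. Reveal clusters one at a time. By the Markov property and FKG, the same bound applies to the remainder after each discovery.

(ii) Each such cluster crosses one of finitely many rectangles. Reveal the lowest crossing of the $k$-th crossing cluster of a rectangle, and everything below it. With conditional probability at least $c$, this crossing is joined to the top side, which excludes a further cluster. ∎

### 3.3 A fixed boundary is not touched

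**Proposition 4.** *Let uniformly bounded wired domains of sign $+$ converge to $\Omega$ in the Carathéodory sense. For every compact $\mathcal K\subset\Omega$ and $p>0$, there is a compact $\mathcal K'\subset\Omega$ such that*
$$\limsup_{\delta\to0}P\big(\text{an }(\omega^+)^*\text{-path from }\mathcal K\text{ leaves }\mathcal K'\big)\le p .$$

*Proof.* Write $\leftrightarrow$ for connection by an $(\omega^+)^*$-path. Let $d(y)=\operatorname{dist}(y,\partial\Omega)$, and set $\hat Q_y=B(y,d(y)/5)$ and $Q_y=B(y,d(y)/20)$.

*Step 1: a Green function bound.* Suppose $B(z,d(z)/2)$ and $B(y,d(y)/2)$ are disjoint. We claim that
$$\limsup_{\delta\to0}P(\hat Q_z\leftrightarrow\hat Q_y)\le C\,G_\Omega(z,y).\tag{3}$$
The connection is a decreasing event. By FKG, at a constant cost we may also require $\omega^-$ circuits around $\hat Q_z$ and $\hat Q_y$ inside these two discs.

Both circuits are then crossed by one $(\omega^+)^*$-cluster. This cluster lies in a hole of some $\omega^+$-cluster. Let $\mathcal H$ be the $\omega^*$-cluster lining that hole. The even holes of $\mathcal H$ have $\omega^+$ rims and cannot be entered. So both circuits, and with them $z$ and $y$, lie in odd holes of $\mathcal H$.

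By (2), $\langle h_\delta(z)h_\delta(y)\rangle$ is four times the mean number of clusters with this property. Now (B) gives (3).

*Step 2: a bounded first moment.* By a finite covering we may take $\mathcal K=\hat Q_z$. Map the unit disc conformally onto $\Omega$, with $0\mapsto z$. Call *level $k$* the image of the circle of radius $1-2^{-k}$.

By Koebe's theorem, level $k$ is covered by the discs $Q_y$ centred at $O(2^k)$ of its points. The corresponding discs $\hat Q_y$ lie beyond level $k-m$, for a universal $m$. Let $J$ be the set of these centres with $\mathcal K\leftrightarrow\hat Q_y$, and let $Z\le|J|$ count those with $\mathcal K\leftrightarrow Q_y$. Since $G_\Omega(z,y)\le C2^{-k}$, for all large $k$ we have
$$\limsup_{\delta\to0}\langle|J|\rangle\le C.\tag{4}$$

*Step 3: extinction.* We argue as for a critical branching process. Fix $M$ and put $q_j=P(Z\le j,\ 1\le|J|\le M)$. For $j\ge1$, let $E_y$ be the event that:

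- $y\in J$;
- $|J|\le M$;
- at most $j-1$ of the discs $Q_{y'}$, $y'\ne y$, are joined to $\mathcal K$.

Given the configuration outside $\hat Q_y$, the first condition is determined and the other two are increasing. So we may add an $\omega^+$ circuit in $\hat Q_y\setminus Q_y$ at a constant cost, and this forces $Z\le j-1$. Therefore
$$q_j-q_{j-1}\le\sum_yP(E_y)\le C\sum_yP(y\in J,\ Z\le j-1,\ |J|\le M)\le CM\,q_{j-1}.$$
Iterating and using (4), for small $\delta$,
$$P(J\ne\emptyset)\le C/M+(1+CM)^Mq_0 .$$

On the event defining $q_0$, dual paths from $\mathcal K$ pass level $k-m$ but do not reach level $k$. These events are disjoint for values of $k$ spaced $m+1$ apart. Among $n$ such values, one has $q_0\le1/n$. So the last of the $n$ levels is passed with probability at most $C/M+(1+CM)^M/n$. Choose $M$ large, and then $n$. ∎

**Corollary 5.** *In the same setting, for $\varepsilon,p>0$ there is $\eta>0$ such that the following has probability at least $1-p$ for small $\delta$. Some $\omega^+$ circuit surrounds $\mathcal K$ and stays at distance more than $\eta$ from the boundary, and from every $(\omega^+)^*$-cluster that touches the boundary or has diameter at least $\varepsilon$.*

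*Proof.* Proposition 4 gives $n$ nested annular layers around $\mathcal K$, compactly contained in $\Omega$, such that with high probability no dual path crosses any of them. Each cluster then meets at most two layers. Clusters touching the boundary meet at most the last layer.

By Lemma 3, if $n$ was chosen large enough, three consecutive layers avoid all the clusters in question with high probability. The middle one contains the required circuit. ∎

## 4. Boundary interfaces

We now derive Theorem 1 from two bulk estimates, which are proved in Section 5.

Let $I(m,n)$ be the event that an interface arc crosses the annulus of radii $m<n$. Given $\varepsilon$ and $M$, call a square $Q$ of side $s$ *poor* if some interface arc goes from $Q$ to distance $3s$ from its centre while meeting fewer than $M^{3/2-\varepsilon}$ grid squares of side $s/M$. Both events depend only on $x$.

**Proposition 6.** *(a) For small $r$, $\ \limsup_{n\to\infty}P^2_{B_{4n}}\big(I(rn,n)\big)\le Cr^{1/2}$.*

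*(b) For each $\varepsilon>0$, $\ p(M):=\limsup_{s\to\infty}P^2_{B_{16s}}(Q\text{ is poor})$ tends to $0$ as $M\to\infty$.*

### 4.1 Upper bound

Suppose an edge at distance $d$ from the boundary belongs to $\gamma$. Then $I(rn_j,n_j)$ occurs around it for all $n_j=n_0(9/r)^j\le d/9$.

Condition successively on $x$ outside $B_{8n_j}$, working inwards. If $n_0=n_0(r)$ is large, Lemma 2(ii) and Proposition 6(a) bound each conditional probability by $Cr^{1/2}$. Taking $r$ small, the edge belongs to $\gamma$ with probability at most $C_\varepsilon d^{-1/2+\varepsilon}$. Summing over edges gives $\langle l\rangle\le C_\varepsilon L^{3/2+\varepsilon}$.

### 4.2 The interface leaves the boundary

Let $\theta=(\log L)^{-2}$, and let $\Lambda_\theta$ be the set of points at distance at least $\theta L$ from the boundary.

**Lemma 7.** *The interface $\gamma$ meets $\Lambda_\theta$ with probability at least $c$.*

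*Proof.* If it does not, $\Lambda_\theta$ lies entirely to its right or entirely to its left.

*First case: $\Lambda_\theta$ lies to the right.* Then no $\omega^+$-path joins the left side to $\Lambda_\theta$. Write the law as $\nu(\,\cdot\mid\mathcal D)$. The crossing bounds, applied in $c/\theta$ disjoint half-discs along the left side, give this event $\nu$-probability at most $e^{-c/\theta}$.

On the other hand, $\nu(\mathcal D)\ge L^{-C}$. Indeed, $\mathcal D$ holds if the edges near the two endpoints of $\gamma$ are not in $\omega^+$, and a chain of $O(\log L)$ circuits of $\omega^-$ runs between these endpoints. All these events are decreasing, so FKG applies. The first case therefore has probability $o(1)$.

*Second case: $\Lambda_\theta$ lies to the left.* Then a colour-1 circuit surrounds $\Lambda_{2\theta}$. Apply Corollary 5 inside the outermost one. Up to probability $o(1)$, the following two events occur:

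- the union $\mathcal C$ of the colour-3 bond clusters meeting the right arc avoids $\Lambda_{2\theta}$;
- an $\omega^+$ circuit in $\Lambda_{2\theta}$ surrounds the central square of side $3L/4$.

We show that, given any such $\mathcal C$, the second event has probability at most $1-c$.

Delete $\mathcal C$, and compare the conditional law with the law that is wired on the left arc and free elsewhere. The remaining sites of the right arc have $t=-$, and may be fixed to colour 2. Each edge to $\mathcal C$ contributes a factor $w-1\le1$ when its other end has $t=+$. The relative density is thus decreasing. By FKG, passing to the wired/free law only increases the probability of the circuit. So does wiring the vertical crosscut at distance $L/4$ from the left side.

The centre now lies in a domain with one wired arc and one free arc, both of harmonic measure at least $c$. Give the free arc height 1. In (2) this fixes the sign of the dual cluster of that arc and leaves all other signs fair.

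Given $(t,\omega)$, the mean height at the centre is therefore at most 2. It is zero if the wired cluster surrounds the centre. By (B) and compactness, the unconditional mean is at least $c$. Hence the wired cluster surrounds the centre with probability at most $1-c/2$. The circuit would imply that it does. ∎

### 4.3 Lower bound

We use a multiscale count, in the spirit of [24]. Take grids of sides $s_k=s_0M^{-k}$, with $s_0$ of order $\theta^3L$. Give each square $Q$ the weight $u(Q)=(d_Q/L)^2$, where $d_Q$ is the distance from its centre to the boundary. Put
$$N_k=\sum_{Q\text{ of side }s_k}u(Q)\,P(\gamma\text{ meets }Q).$$
Lemma 7 gives $N_0\ge c\theta^2$. The squares with $d_Q<100s_k$ have total weight at most $Cs_k/L$.

For any other square, let $Q'$ be the concentric disc of radius $33s_k$. Whether $\gamma$ meets $Q'$ is determined by following $\gamma$ until it first does so, hence by $x$ outside the disc of radius $32s_k$. For $s_k\ge s_*(M)$, Lemma 2(ii) gives
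$$P(\gamma\text{ meets }Q,\ Q\text{ is poor})\le C\big(p(M)+M^{-1}\big)\,P(\gamma\text{ meets }Q').$$
Nearby squares have comparable weights, so $\sum_Qu(Q)P(\gamma\text{ meets }Q')\le CN_k$.

Each visited square that is not poor yields $M^{3/2-\varepsilon}$ visited squares of the next grid. Each of those is counted a bounded number of times. Consequently
$$N_{k+1}\ge cM^{3/2-\varepsilon}\Big[\big(1-Cp(M)-C/M\big)N_k-Cs_k/L\Big],$$
with $c,C$ independent of $M$.

Choose $M$ large. Since $s_0/L\ll N_0$, induction gives $N_{k+1}\ge M^{3/2-2\varepsilon}N_k$ until $s_k$ reaches $s_*(M)$. As $\langle l\rangle\ge cN_k$, we obtain $\langle l\rangle\ge L^{3/2-3\varepsilon}$ for large $L$. This completes the derivation of Theorem 1. ∎

## 5. Bulk interfaces

In this section $D$ is a Jordan domain with boundary colour 1 or 2. We show that limits of 1-paths lie in positive carpets, and then deduce Theorem 2 and Proposition 6.

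### 5.1 A spin path is accompanied by a bond path

Let $\mathcal B$ be a disc with $2\mathcal B\subset D$. Let $\mathcal B_1,\mathcal B_2$ be discs centred on $\partial\mathcal B$, with radius $\rho$ small compared with the distance between them. Call an $\omega^+$-path *$(\varepsilon,\eta)$-clear* if it stays at distance at least $\eta$ from all $\omega^*$-clusters of diameter at least $\varepsilon$.

**Lemma 8.** *Let $\mathcal F$ be the event that a 1-path joins $\mathcal B_1$ to $\mathcal B_2$ in $\mathcal B$, but no $(\varepsilon,\eta)$-clear path joins $3\mathcal B_1$ to $3\mathcal B_2$ in $2\mathcal B$. For every $\varepsilon>0$,*
$$\lim_{\eta\to0}\limsup_{\delta\to0}P(\mathcal F)=0.$$

*Proof.* We may assume $\varepsilon,\eta<\rho/10$.

*Step 1: removing large clusters of colour 3.* Let $N$ count the $\omega^+$-clusters of diameter at least $\rho/10$ that meet $\mathcal B$. Let $\mathcal G$ be the event that they all have colour 1. Given $(t,\omega)$, both $\mathcal F$ and $\mathcal G$ are increasing in the independent signs $\sigma$. Harris' inequality gives
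$$P(\mathcal F)\le2^MP(\mathcal F\cap\mathcal G)+P(N>M).$$
By Lemma 3, it suffices to treat $\mathcal F\cap\mathcal G$.

*Step 2: exploration.* Call the two arcs of $\partial\mathcal B$ between $\mathcal B_1$ and $\mathcal B_2$ the bottom and the top. Let $\Gamma$ be the lowest 1-path crossing $\mathcal B\setminus(\mathcal B_1\cup\mathcal B_2)$.

For $0\le s\le1$, obtain $W_s$ by increasing the radius of $\mathcal B$ by $s\rho$ and removing $(3-s)\mathcal B_1$ and $(3-s)\mathcal B_2$. Let $\Omega_s$ be the top component of $W_s\setminus\Gamma$.

Reveal $x$ on and below $\Gamma$, and reveal $(t,\omega)$ outside $\Omega_1$. On $\mathcal G$, the clusters of the revealed colour-3 sites are too small to get around $\Gamma$ and reach $\Omega_1$. That none reaches $\Omega_1$ can be read from the revealed data. In that case the conditional law $\nu$ in $\Omega_1$ is regular, with $\Gamma$ as a wired boundary of sign $+$.

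*Step 3: comparison with a wired domain.* Consider $\omega^+$-paths from $3\mathcal B_1$ to $3\mathcal B_2$ in $\Omega_{3/4}\cap W_{1/4}$. Let $E$ be the event that each of them comes within distance $\eta$ of $\Gamma$, or of an $(\omega^+)^*$-path that touches $\Gamma$ or has diameter at least $\varepsilon$. Then $\mathcal F$ implies $E$, and $E$ is determined in $W_{1/2}$. By Lemma 2(i),
$$\nu(E)\le C\,P^1_{\Omega_{3/4}}(E).$$

Apply Corollary 5 with $\mathcal K$ the top side of $W_{1/4}$. A circuit in $\Omega_{3/4}$ surrounding $\mathcal K$ separates this side from the bottom side. It therefore crosses $W_{1/4}$ from left to right, and $E$ fails.

The resulting bound is uniform in $\Gamma$. Indeed, the domains $\Omega_{3/4}$ are bounded and contain a fixed neighbourhood of $\mathcal K$, so every sequence of them has a Carathéodory-convergent subsequence. ∎

### 5.2 Limits of spin paths

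Pass to a subsequence and use Skorokhod's representation, so that the convergence in (C) is almost sure. Include in this coupling the largest available $\eta$ in Lemma 8, for each rational choice of discs and of $\varepsilon$. Its limit is almost surely positive. Include also the countably many explorations used in the next proof.

**Lemma 9.** *Almost surely, for all rational discs as above, the following holds. If 1-paths join $\mathcal B_1$ to $\mathcal B_2$ in $\mathcal B$ for arbitrarily small $\delta$, then a positive carpet meets the closures of both $3\mathcal B_1$ and $3\mathcal B_2$.*

*Proof.* Fix a small $\varepsilon$, and let $\Sigma$ be a limit of the clear paths $\Sigma_\delta$. It avoids all limit clusters of diameter greater than $\varepsilon$. Let $O$ be the smallest hole containing $\Sigma$.

By minimality, any CLE$_4$ loop drawn in $O$ whose interior meets $\Sigma$ has diameter at most $\varepsilon$. So $\Sigma$ lies within $\varepsilon$ of $X_O$. Only finitely many holes are large enough to contain $\Sigma$, so we may let $\varepsilon\to0$. It remains to show that $O$ is positive.

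Suppose $O\neq D$. Choose a rational polygon $A$ attached to $\partial D$ and disjoint from $\overline O$, whose interior meets every limit cluster surrounding $O$. Reveal all $\omega^*$-clusters meeting $A$. The unrevealed component containing a chosen rational point of $O$ is a wired domain $V_\delta$. By (C), $V_\delta\to O$ in the Carathéodory sense.

Let $m$ be the limit of the boundary height of $V_\delta$. By (B), in the limit of these explored domains, $h$ equals $am$ plus a conditionally zero-boundary GFF. Conformal averages of $h$ near $\partial O$ therefore converge to $am$. By (D) they also converge to the label of $O$, so the two are equal. Thus $O$ is positive exactly when $V_\delta$ has sign $+$. For $O=D$, take $V_\delta$ to be the whole domain, and the same statement holds.

If $V_\delta$ had sign $-$, an $\omega^*$-cluster inside $V_\delta$ would surround $\Sigma_\delta$. Its limit would have a hole containing $\Sigma$, and hence containing $O$. This is impossible if $O=D$. Otherwise that cluster would meet $A$ and would have been revealed, which is again a contradiction. ∎

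**Proposition 10.** *Almost surely, every Hausdorff limit $\Xi\subset D$ of 1-paths that is not a point lies in a single positive carpet.*

*Proof.* First let $\Xi'$ be such a limit, of small diameter compared with its distance to $\partial D$. Let $Z(\Xi')$ be the set of its points on the boundary of its smallest enclosing disc. This set contains two points whose distance is at least the radius of the disc.

Given distinct $y,y'\in Z(\Xi')$, apply Lemma 9 with $\mathcal B$ slightly larger than this disc and with $\mathcal B_1,\mathcal B_2$ shrinking to $y,y'$. By (P1), one positive carpet contains both points. By disjointness, a single positive carpet $X(\Xi')$ contains all of $Z(\Xi')$.

The map $\Xi'\mapsto X(\Xi')$ is locally constant. Indeed, if $\Xi_n'\to\Xi'$, the sets $Z(\Xi'_n)$ accumulate on $Z(\Xi')$. The carpets $X(\Xi'_n)$ range over finitely many disjoint closed sets, so they eventually equal $X(\Xi')$.

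Now fix a small $d>0$ and a point $y\in\Xi$. Start at a lattice vertex converging to $y$, and follow the 1-path until the part traversed has diameter $d$. Successive initial segments differ by at most $\delta$ in Hausdorff distance. A subsequential limit of this chain is thus a connected family of limit sets, totally ordered by inclusion. It is an arc in the space of compact sets, with endpoint $\{y\}$.

The carpet $X(\cdot)$ is constant on the rest of this arc. It therefore contains $y$ and has diameter at least $d/2$. So $\Xi$ is covered by the finitely many positive carpets of that size. They are closed and disjoint, and $\Xi$ is connected. ∎

### 5.3 Scaling limit and bulk estimates

*Proof of Theorem 2.* (a) Suppose 1-paths from the boundary reached, in the limit, the interior of a CLE$_4$ loop of $D$. A portion of them would converge to a subset of $D$ with points strictly on both sides of the loop. This contradicts Proposition 10 and (P2).

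Conversely, suppose a disc centred at an interior point of $D$ in $X_D$ avoided the boundary bond cluster. It would lie in the filling of one $\omega^*$-cluster. In the limit it would lie within one closed CLE$_4$ loop, which is impossible. Since the boundary bond cluster has colour 1, (a) follows.

(b) An interface arc runs alongside a 1-path and is itself an $\omega^*$-path. Its limit therefore lies both in a positive carpet and in a limit cluster. By (P2) it is an arc of one of the Jordan curves in (D), so it has dimension $3/2$. This argument also applies with boundary colour 2. ∎

*Proof of Proposition 6.* (b) Rescale so that $s=1$. Only finitely many of these Jordan curves have diameter at least 1. Cut each into finitely many short arcs, so that every subarc of diameter at least 1 contains one of them.

Each short arc has dimension $3/2$. For $M$ above an almost surely finite threshold, it therefore meets at least $9M^{3/2-\varepsilon}$ squares of side $1/M$. A sufficiently close lattice arc meets at least a ninth as many. Hence $p(M)\to0$.

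(a) Rescale so that $n=1$ and $D=B_4$. On $I(r,1)$, the interface provides an $\omega^*$-path across the annulus.

With probability $1-o(1)$ there is also an $\omega$-path from $B_{2r}$ to $\partial B_{3/4}$. Otherwise an $\omega^*$ circuit would lie between them. Its limit cluster would separate $\overline B_r$ from $\partial B_1$, whereas by Proposition 10 one carpet meets both. This contradicts (P2).

Let $T$ be the event that $B_{2r}$ is joined to $\partial B_{1/2}$ by an $\omega^*$-path and to $\partial B_{3/4}$ by an $\omega^+$-path. By Lemma 2(i) and the symmetry between the two signs,
$$P^2_{B_4}\big(I(r,1)\big)\le C\,P^1_{B_2}(T)+o(1).$$

Condition on the configuration in $B_{1/2}$. What remains of $T$ is increasing. By FKG, at a constant cost we may add an $\omega^+$ circuit in $B_{3/4}\setminus B_{1/2}$ joined to $\partial B_2$. The boundary cluster then meets $B_{2r}$.

By Theorem 2(a), in the limit the CLE$_4$ carpet meets $\overline B_{2r}$. By (C), the dual path lies within a closed CLE$_4$ loop. This loop must therefore meet $\overline B_{2r}$ and leave $B_{1/2}$. By (D), this has probability at most $Cr^{1/2}$. ∎

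## 6. Summary and conclusions

We have shown that the interfaces bounding a single colour have length exponent $3/2$ at the FZ point. This covers $(1|2+3+4)$, $(1|2)$, $(1|3)$, and the colour-1 interfaces of $(1|2+3)$ and $(1|2+4)$. The two values $d_1$ and $d_3$ assigned to them in [3] merge into one. That value is constant on the interval of couplings considered, so it does not reflect the parafermionic algebra.

The decoupled point gives a consistency check, which was not used above. There, the sites not of colour 1 are the minus sites of either of two independent Ising models. Each model gives a CLE$_3$ [25], that is, the cluster boundaries of a Brownian loop soup of central charge $1/2$. Superposing the two soups gives central charge 1, and hence CLE$_4$ [26], in agreement with Theorem 2.

The smaller numerical values must be finite-size effects. Our proof suggests a reason: the first moment in (4) is marginal, and extinction in Proposition 4 is correspondingly slow. We therefore expect logarithmic corrections along the whole line, like those that affect the same measurements at the Potts point [4]. As an illustration, a factor $(\log L)^{-1/2}$ would lower the effective exponent to about $1.43$ at $L=10^3$. We have not proved the form of these corrections.

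Our results do not cover the interfaces with two colours on each side, such as $(1+2|3+4)$ and $(1+3|2+4)$. Nor do they cover the convention in which diagonal sites of colour 1 are connected. The first of these interfaces has dimension $11/8$ at the decoupled point, so it requires a different argument.
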